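# The Riemannian Penrose inequality with flat or hyperbolic conformal infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp Riemannian Penrose inequality, with rigidity, for asymptotically locally hyperbolic $n$-manifolds that retract onto their conformal infinity. The conformal infinity may be flat, with $3\le n\le7$, or hyperbolic, with $n=3,4$. No sign is assumed for the mass aspect, and the bound uses the total area of a possibly disconnected horizon. The proof maximizes a new quasi-local mass over outer-minimizing hypersurfaces. A maximizer satisfies a stability-type inequality, which we compare with the Yamabe bound forced by a map of nonzero degree.

## 1. Introduction

Let $n\ge3$ and $d=n-1$. Let $(N^d,\gamma)$ be closed, connected and oriented, with constant curvature $-\kappa$, where $\kappa\in\{0,1\}$. Let $(M^n,g)$ be a smooth, connected, oriented manifold with boundary. It is *asymptotically locally hyperbolic* (ALH) with conformal infinity $N$ if the complement of a compact set is $(r_0,\infty)\times N$, and there
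$$g=b+r^{2-n}h+o_2(r^{-n}),\qquad b=\frac{\mathrm dr^2}{r^2-\kappa}+r^2\gamma .$$
Here $h$ is a smooth symmetric 2-tensor on $N$. The remainder and its first two $b$-covariant derivatives have $b$-norm $o(r^{-n})$. The *mass aspect* and the *mass* are
$$\mu=\frac n{2d}\operatorname{tr}_\gamma h,\qquad m=\frac1{|N|}\int_N\mu .$$

The models are the Kottler exteriors
$$\frac{\mathrm d\varrho^2}{\varrho^2-\kappa-2m\varrho^{2-n}}+\varrho^2\gamma,\qquad \varrho\ge R_0,$$
where $R_0$ is the largest zero of the denominator, assumed positive and simple. Thus $2m=R_0^n-\kappa R_0^{n-2}$.

Mass bounds in this setting need a topological hypothesis, as the negative-mass Horowitz–Myers solitons show. We use the retraction condition, as in [AHK]:

**(T)** The projection of the end onto $N$ extends to a continuous map $\pi:M\to N$.

The boundary is *outer-minimizing* if no hypersurface enclosing it has smaller area. It is *strictly* outer-minimizing if every other enclosing hypersurface has larger area. An outermost minimal boundary is strictly outer-minimizing.

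**Theorem A.** *Suppose that $\kappa=0$ and $3\le n\le7$, or that $\kappa=1$ and $n\in\{3,4\}$. Let $(M^n,g)$ be ALH and satisfy (T). Assume that $\mathrm{Sc}_g\ge-n(n-1)$ and that $\partial M$ is minimal and outer-minimizing. Then*
$$m\ \ge\ \frac12\left[\left(\frac{|\partial M|}{|N|}\right)^{\frac n{n-1}}-\kappa\left(\frac{|\partial M|}{|N|}\right)^{\frac{n-2}{n-1}}\right].\tag{1}$$
*If equality holds and $\partial M$ is strictly outer-minimizing, then $(M,g)$ is isometric to a Kottler exterior of mass $m$.*

**Corollary B.** *Let $\kappa=1$. Let $(M^n,g)$ be ALH and satisfy (T), with $\mathrm{Sc}_g\ge-n(n-1)$. Suppose $H_{\partial M}\le0$ for the normal pointing into $M$. Then $m>-1/(3\sqrt3)$ if $n=3$, and $m>-1/8$ if $n=4$. Both constants are sharp.*

### Previous results

The asymptotically flat inequality is due to Huisken–Ilmanen [HI], Bray [B2] and Bray–Lee [BL], and in all dimensions to Bi–Zhu [BZ]. The recent preprints [O] treat three-dimensional asymptotically hyperbolic data with spherical infinity.

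For $n=3$ and conformal infinity of positive genus, versions of (1) were conjectured by Gibbons [Gi] and Chruściel–Simon [CS]. The form above is formulated in [LN] for one horizon component. For genus at least two it is still listed as conjectural in [Gr] (November 2026). The best results I know are the following.

* Lee and Neves [LN] proved the three-dimensional inequality when $\sup\mu\le0$, with $\sup\mu$ in place of $m$ and the area of one horizon component.
* For $N=T^2$, Alaee, Hung and Khuri [AHK] proved a Penrose-type inequality whose constant depends on the solution of an elliptic equation on $M$.
* For flat infinity, $m\ge0$ is known with rigidity [CGNP, AHK, HJ]. See also [GT].
* The sharp inequality is known for certain graphs [dLG, GWWX].

Theorem A gives the conjectured inequality for every positive genus, with the true mass, no sign condition and the total horizon area. For $n\ge4$ I know of no earlier sharp Penrose inequality for general manifolds with these ends. The four-dimensional case of Corollary B also appears to be new.

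We do not treat $n\ge8$ or weaker asymptotics. For $\kappa=1$ and $5\le n\le7$, the only missing ingredient is inequality (2) below, which would follow from the degree Yamabe conjecture of [CJ].

### Method

Chen and Jin [CJ] bound the volume of hypersurfaces in $N^3\times S^1$ as follows. A minimizer has a component of nonzero degree over $N$. Stability bounds the Yamabe constant of that component from below, and the degree bounds it from above.

We apply this idea to a different variational problem. For a hypersurface $\Sigma$ of area $R^d|N|$, put
$$\mathfrak m=\frac12\left(\frac1{|N|}\int_\Sigma\Big(1-\frac{(n-2)\kappa}{nR^2}-\frac{H^2}{d^2}\Big)^{d/n}\right)^{n/d}-\frac\kappa nR^{n-2}.$$
On $\partial M$ this is the right side of (1). The Euler–Lagrange equation of $\mathfrak m$ is a stability-type inequality with exactly the borderline constant. It follows that the maximum of $\mathfrak m$ at a given area is nondecreasing in the area (§4). A calibration bounds its limit by $m$ (§5).

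Minimizing hulls are used as in [HI]. Replacing a flow by a family of variational problems is in the spirit of Bray's thesis [B1].

## 2. The spectral inequality

For a hypersurface with unit normal $\nu$ and second fundamental form $A$, write
$$\eta=\frac Hd,\qquad L=-\Delta-\mathrm{Ric}(\nu,\nu)-|A|^2 .$$
A normal variation of speed $\psi$ changes $H$ by $L\psi$. Set
$$\lambda(R)^2=1-\frac{(n-2)\kappa}{nR^2}.$$
A closed connected two-sided hypersurface $\Gamma$ is *essential* if $\pi|_\Gamma$ has nonzero degree. A hypersurface homologous to $\{r\}\times N$ has total degree one, so it has an essential component.

**Lemma 1.** *Let $\Gamma$ be smooth and essential, with $|\Gamma|\le R^d|N|$. Then the first eigenvalue of*
$$P=L-\tfrac{nd}2\big(\lambda(R)^2-\eta^2\big)$$
*is nonpositive. If it is zero, then $\Gamma$ is umbilic, $\mathrm{Sc}_g=-nd$ along $\Gamma$, $\mathrm{Sc}_\Gamma=-d(d-1)\kappa R^{-2}$, and $P=-\Delta$. If in addition $\kappa=1$, then $|\Gamma|=R^d|N|$.*

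*Proof.* The Gauss equation gives
$$2P=-2\Delta+\mathrm{Sc}_\Gamma+d(d-1)\kappa R^{-2}-\big(\mathrm{Sc}_g+nd+|A^\circ|^2\big),$$
where $A^\circ$ is the trace-free part of $A$. Let $\Lambda$ be the first eigenvalue of $-2\Delta+\mathrm{Sc}_\Gamma$. It suffices to show that
$$\Lambda\le-d(d-1)\kappa\,(|N|/|\Gamma|)^{2/d},$$
with equality only if $\mathrm{Sc}_\Gamma$ is constant.

If $d=2$, nonzero degree gives $\chi(\Gamma)\le\chi(N)$. Test with the constant function and use Gauss–Bonnet.

If $d\ge3$, the Yamabe constant of the induced metric satisfies
$$Y(\Gamma)\le-d(d-1)\kappa|N|^{2/d}.\tag{2}$$
For $\kappa=0$, a finite cover of $\Gamma$ maps to $T^d$ with nonzero degree, so it admits no metric of positive scalar curvature [SY]. For $\kappa=1$ and $d=3$, (2) is [CJ, Lemma 2.3]. It follows from the computation of the Yamabe invariant through Perelman's geometrization, together with degree monotonicity of simplicial volume.

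Let $v$ be a Yamabe minimizer with $\|v\|_{2d/(d-2)}=1$. Since $\int v^2\le|\Gamma|^{2/d}$,
$$\Lambda\int v^2+\frac{2d}{d-2}\int|\nabla v|^2\le Y(\Gamma)\le-d(d-1)\kappa\Big(\frac{|N|}{|\Gamma|}\Big)^{2/d}\int v^2 .$$
In the equality case $v$ is constant, and hence so is $\mathrm{Sc}_\Gamma$. ∎

Define $R_0$ by $|\partial M|=R_0^d|N|$. The boundary is stable, so Lemma 1 applied to an essential component gives $\lambda(R_0)^2\ge0$. We take $\lambda(R)\ge0$ for $R\ge R_0$. The function $R^n-\kappa R^{n-2}$ is strictly increasing on $[R_0,\infty)$.

## 3. Outer-minimizing regions

Extend $(M,g)$ smoothly across its boundary by a collar $E_0$, with frontier $\partial E_0=\partial M$. Let $M_t$ be the complement of $\{r>t\}$ in the extension.

A *region* is a bounded closed domain $E\supset E_0$ with the following properties:

* every component of $E$ meets $E_0$;
* $\partial E$ is a closed embedded hypersurface, of class $W^{2,p}$ for all $p<\infty$, with bounded outward mean curvature $H$.

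Define $R(E)$ by $|\partial E|=R(E)^d|N|$, and let $\operatorname{Vol}E$ be the volume of $E\cap M$.

We call $E$ outer-minimizing if it minimizes perimeter among its bounded supersets, and strictly so if it is the only minimizer. An outer-minimizing region has $H\ge0$. Its complement has no bounded component, and is therefore connected.

Near a $C^1$ hypersurface we use smooth tubular coordinates $(x,z)$, with $\partial_z$ pointing outward and volume element $\mathrm dx\,\mathrm dz$. A graph $z=u(x)$ has area $\int\mathcal A(x,u,Du)\,\mathrm dx$ and mean curvature
$$H[u]=-\operatorname{div}\mathcal A_{Du}+\mathcal A_u .$$
The weak Harnack inequality [GiT, Theorem 8.18] gives the strong maximum principle: if $u_2\ge u_1$, $H[u_2]\ge H[u_1]$, and the graphs touch, then they coincide.

**Lemma 2 (hulls).** *Every region $E$ has a largest bounded superset $E^*$ of least perimeter. It is a strictly outer-minimizing region, and its mean curvature satisfies*
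$$0\le H^*\le H_+\mathbf 1_{\partial E}\quad\text{a.e. on }\partial E^*.\tag{3}$$

*Proof.* The slices $\{r=t\}$ are strictly mean-convex for large $t$ and serve as barriers. So minimizers exist and lie in a fixed $M_t$. A union of two minimizers is a minimizer, so there is a largest one. A component missing $E$ could be discarded, so there is none.

In dimension less than eight, a perimeter minimizer with a $C^{1,1/2}$ obstacle has $C^{1,1/2}$ boundary [HI, Theorem 1.3]. Away from the obstacle it is smooth and minimal.

The bound (3) is the Lewy–Stampacchia inequality, whose proof we recall. Near a contact point the boundaries are graphs $u^*\ge u$. Put $v=u^*-u$. The distribution $H[u^*]$ is a nonnegative measure supported on $\{v=0\}$. Test $H[u^*]-H[u]$ against $\psi(1-v/\varepsilon)_+$, with $\psi\ge0$. The term in which the second factor is differentiated is at most
$$-\varepsilon^{-1}\int_{\{0<v<\varepsilon\}}\psi\,(c|Dv|^2-Cv|Dv|)\le C'\varepsilon .$$
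The other terms tend to zero, because $Dv=0$ on $\{v=0\}$. Letting $\varepsilon\to0$ gives (3), and $W^{2,p}$ regularity follows. ∎

Let $\mathcal C$ be the class of outer-minimizing regions with $H\le2d$.

**Lemma 3 (compactness).**

(a) *For $E\in\mathcal C$, each point of $\partial E$ has a neighbourhood in $\partial E$ that is a graph over a disc of uniform radius, with uniform $W^{2,p}$ bounds for each $p$.*

(b) *A sequence in $\mathcal C$ with bounded areas has a subsequence converging to a member of $\mathcal C$. The boundaries converge in $C^1$ with multiplicity one, and their mean curvatures converge weakly-∗ in $L^\infty$.*

*Proof.* (a) The metric has uniform $C^2$ bounds in charts of uniform size. Comparison with $E\cup B_t$ gives $|\partial E\cap B_t|\le Ct^d$ for small balls.

Suppose the scale-invariant $C^{1,1/2}$ graphical radius has no uniform lower bound. Rescale at points where it is within a factor two of its infimum on $\partial E$, so that it equals one there. The rescaled mean curvatures tend to zero. By interior $W^{2,p}$ estimates, the pointed hypersurfaces subconverge in $C^{1,\alpha}$ for every $\alpha<1$. The limit is a complete, nonflat, two-sided minimal immersion in $\mathbb R^n$ with Euclidean area growth. It is a limit of embeddings, so by the maximum principle it finitely covers a properly embedded hypersurface.

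Push a compact piece of $\partial E$ outward through a small nonnegative graph, and add the swept set to $E$. The new boundary is contained in the union of the graph and the unmoved part of $\partial E$. So the graph has at least the area of the piece that it replaces. This property passes to the limit, which is therefore stable. Since $d\le6$, the Schoen–Simon Bernstein theorem [SS] says that it is flat. This contradiction proves (a).

(b) By (a) and the area bound, the components of $\partial E$ have bounded number and diameter. A component far out in the end would lie in a coordinate ball and bound a compact domain there. That domain would contain either a bounded component of the complement of $E$, or a component of $E$ missing $E_0$. Both are impossible. So the regions lie in a fixed $M_t$, and their boundaries subconverge as immersions, in $C^{1,\alpha}$ and weakly in $W^{2,p}$.

Sheets of the limit can meet only tangentially. Near such a point the approximating sheets are ordered graphs, and the slabs between them lie alternately in $E$ and in its complement. A slab in the complement is impossible: filling it over a small disc of radius $t$ saves area of order $t^d$ and costs $O(t^{d+1/2})+o(1)$.

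So exactly two sheets meet, with $E$ between them. Their outward normals are opposite and both have $H\ge0$. By the maximum principle they coincide near the point. The set of double points is thus open and closed. If it were nonempty, an entire component of $E$ would be a slab with volume tending to zero. This is impossible, because each component contains a component of $E_0$.

The limit is therefore embedded, with multiplicity one. Ambient diffeomorphisms tending to the identity in $C^1$ carry it to the approximating regions, so it belongs to $\mathcal C$. ∎

## 4. The quasi-local mass and its monotonicity

For $E\in\mathcal C$ and a number $\lambda$ with $\eta\le\lambda$ on $\partial E$, set
$$Q_\lambda(E)=\Big(\frac1{|N|}\int_{\partial E}(\lambda^2-\eta^2)^{d/n}\Big)^{n/d}.$$
For $0\le\varepsilon\le1$, let $\lambda_\varepsilon(R)=\sqrt{\lambda(R)^2+\varepsilon}$. Call $E\in\mathcal C$ *$\varepsilon$-admissible* if $\eta\le\lambda_\varepsilon(R)$, where $R=R(E)$. In that case define
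$$\mathfrak m_\varepsilon(E)=\tfrac12Q_{\lambda_\varepsilon(R)}(E)-\tfrac\kappa nR^{n-2}.$$
We omit $\varepsilon$ when it is zero. The collar $E_0$ is admissible, and
$$\mathfrak m(E_0)=\tfrac12(R_0^n-\kappa R_0^{n-2}).$$
The integrand is continuous in $(\lambda,\eta)$ and concave in $\eta$. Hence $\mathfrak m_\varepsilon(E)$ is jointly upper semicontinuous in $(\varepsilon,E)$ under the convergence of Lemma 3. Admissibility is a closed condition.

We may freeze $\lambda$ in the following sense. Suppose $G\in\mathcal C$ has $R'=R(G)\ge R\ge R_0$ and $\eta\le\lambda:=\lambda_\varepsilon(R)$. Then $G$ is $\varepsilon$-admissible, and
$$\mathfrak m_\varepsilon(G)\ge\tfrac12Q_\lambda(G)-\tfrac\kappa nR^{n-2}.\tag{4}$$
Indeed, the reverse Minkowski inequality for the exponent $d/n<1$ gives
$$Q_{\lambda_\varepsilon(R')}(G)-Q_\lambda(G)\ge\frac{2(n-2)\kappa}n\int_R^{R'}\frac{R'^n}{t^3}\,\mathrm dt\ge\frac{2\kappa}n(R'^{n-2}-R^{n-2}).$$

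**Lemma 4 (maximizers).** *Let $0<\lambda\le2$, $\theta\ge0$ and $\delta>0$. Let $E\in\mathcal C$ be strictly outer-minimizing, with $\eta\le\lambda$ and $Q_\lambda(E)>0$. Suppose $E$ maximizes $\frac12Q_\lambda+\theta\operatorname{Vol}$ among all $G\in\mathcal C$ with $\eta\le\lambda$ and $|\partial E|\le|\partial G|\le|\partial E|+\delta$.*

(a) *If $\theta>0$, no component of $\partial E$ is minimal.*

(b) *Every nonminimal component $\Gamma$ is smooth and carries a smooth function $a>0$ with*
$$La\ge\tfrac{nd}2(\lambda^2-\eta^2)a.\tag{5}$$
*Moreover, either $\eta\equiv\lambda$ on $\Gamma$, or $0<\eta<\lambda$ and $a=\frac2n\eta(\lambda^2-\eta^2)^{-1/n}$.*

*Proof.* Define $f(t)=(\lambda^2-t_+^2/d^2)^{d/n}$ for $t\le d\lambda$. It is bounded, concave and nonincreasing. Put $I(G)=\int_{\partial G}f(H)$. For any region $G$ with $H\le d\lambda$, (3) shows that $G^*\in\mathcal C$ has $\eta\le\lambda$, and that
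$$I(G^*)\ge f(0)|\partial G^*|-\int_{\partial G}\big(f(0)-f(H)\big).\tag{6}$$

(a) Push a minimal component outward a distance $t$, obtaining $E_t$. Its mean curvature is $O(t)$, and $|\partial E_t^*|\ge|\partial E|$. By (6), $I(E_t^*)\ge I(E)-O(t^2)$. The volume increases by at least $ct$, contradicting maximality.

(b) By the maximum principle, $\Gamma$ is disjoint from $\partial M$. We may therefore move it in both directions.

*Step 1: variations.* Write $\Gamma$ as a graph $u$ over a smooth closed hypersurface, and fix $p>2d$. The map $u\mapsto H[u]$ is $C^1$ from $W^{2,p}$ to $L^p$. Its derivative $\mathcal L$ is a symmetric elliptic operator in divergence form with $W^{1,p}$ coefficients.

Let $\psi\in W^{2,p}$ satisfy $\xi:=\mathcal L\psi\in L^\infty$. For large $K$, the inverse function theorem solves
$$H[u_t]+K(u_t-u)=H[u]+t(\xi+K\psi).$$
Then $u_t=u+t\psi+o(t)$ in $W^{2,p}$, and the equation gives $H[u_t]=H+t\xi+o(t)$ in $L^\infty$. Let $E_t$ be the resulting region, with the other boundary components fixed. Put $\dot A(\psi)=\int H\psi\,\mathrm dx$. We claim that
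$$|\partial E_t^*|=|\partial E_t|+o(t)=|\partial E|+t\dot A(\psi)+o(t).\tag{7}$$

Write $E_t=\Psi_t(E)$, with diffeomorphisms $\Psi_t=\mathrm{id}+tZ+o(t)$ in $C^1$. The sets $G_t=\Psi_t^{-1}(E_t^*)$ contain $E$, and their perimeters tend to $|\partial E|$. By strictness, $G_t\to E$ in $L^1$. Reshetnyak's continuity theorem now gives
$$|\partial E_t^*|=|\partial G_t|+t\int_{\partial G_t}\operatorname{div}_{\partial G_t}Z+o(t)\ge|\partial E|+t\dot A(\psi)+o(t).$$
Since $|\partial E_t^*|\le|\partial E_t|$, this proves (7).

Let $\theta'\ge0$ be $\theta$ divided by the positive derivative of $\frac12Q_\lambda$ with respect to $I$ at $E$. Define
$$\ell_0(\psi)=\int\big[f(H)(\mathcal A_{Du}\cdot D\psi+\mathcal A_u\psi)+\theta'\psi\big]\mathrm dx,$$
$$\Phi(\xi,\psi)=\int\big[f(H+\xi)-f(H)\big]\mathcal A\,\mathrm dx+\ell_0(\psi).$$
If $\operatorname{ess\,sup}(H+\xi)<d\lambda$ and $\dot A(\psi)>0$, then $E_t^*$ is a competitor for small $t>0$. Concavity of $f$, (6), (7) and maximality then give
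$$\Phi(\xi,\psi)\le0.\tag{8}$$

*Step 2: multipliers.* Let $\Pi$ be the $L^2(\mathrm dx)$ projection onto the finite-dimensional space $\ker\mathcal L$. Let $\mathcal G$ be the Green operator, so that $\mathcal L\mathcal G=1-\Pi$. Consider all $\xi\in L^\infty$ with $\operatorname{ess\,sup}(H+\xi)<d\lambda$, and all $\psi\in\mathcal G\xi+\ker\mathcal L$. The triples
$$(s_0,s_1,\Pi\xi),\qquad s_0\le\Phi(\xi,\psi),\quad s_1\le\dot A(\psi),$$
form a convex subset of $\mathbb R^2\times\ker\mathcal L$. By (8) it misses $(0,\infty)^2\times\{0\}$. Separating these sets gives $c_0,c_1\ge0$ and $k\in\ker\mathcal L$, not all zero, such that
$$c_0\Phi(\xi,\psi)+c_1\dot A(\psi)+\int k\xi\,\mathrm dx\le0$$
for all such $\xi$ and $\psi$.

The functional $\ell=c_0\ell_0+c_1\dot A$ lies in $W^{-1,p}$, and the last inequality forces it to vanish on $\ker\mathcal L$. So there is $\beta\in W^{1,p}$ with $\mathcal L\beta=\ell$ and $\Pi\beta=k$. With $a=\beta/\mathcal A$, the inequality becomes
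$$\int\big(c_0[f(H+\xi)-f(H)]+a\xi\big)\mathcal A\,\mathrm dx\le0 .$$
Thus, at almost every point, $H$ maximizes $t\mapsto c_0f(t)+at$ on $(-\infty,d\lambda]$. In particular $a\ge0$.

*Step 3: the case $c_0>0$.* Normalize $c_0=1$. Since $f'(t)\to-\infty$ as $t\uparrow d\lambda$, we get $\eta<\lambda$ and
$$a=-f'(H)=\tfrac2n\eta(\lambda^2-\eta^2)^{-1/n}.$$
The right side defines a diffeomorphism $(-\lambda,\lambda)\to\mathbb R$, so $H$ is a smooth function of $a\in C^\alpha$. Schauder theory gives $u\in C^{2,\alpha}$. The equation $\mathcal L\beta=\ell$ then gives $\beta,a\in C^{1,\alpha}$. By iteration, $u$ and $a$ are smooth.

The equation $\mathcal L\beta=\ell$ says that $I+c_1\mathrm{Area}+\theta'\operatorname{Vol}$ is stationary at $\Gamma$. In terms of normal variations, it reads
$$La=(f(H)+c_1)H+\theta'\ \ge\ f(H)H=\tfrac{nd}2(\lambda^2-\eta^2)a .$$
Since $H\not\equiv0$, we have $a\not\equiv0$. The strong maximum principle gives $a>0$.

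*Step 4: the case $c_0=0$.* Now $\mathcal L\beta=c_1H\ge0$ and $\beta\ge0$. If $\beta\equiv0$, then $c_1=0$ and $k=0$, which is excluded. So $\beta>0$ by the weak Harnack inequality, and the pointwise maximization forces $H\equiv d\lambda$. Then $\Gamma$ is smooth. The field $\beta\partial_z$ has normal component $a$, so $La=\mathcal L\beta\ge0$. This is (5). ∎

**Proposition 5.** *If $E$ is admissible and $R_1\ge R(E)$, there is an admissible $E_1$ with $R(E_1)=R_1$ and $\mathfrak m(E_1)\ge\mathfrak m(E)$.*

*Proof.* For small $\varepsilon>0$, maximize $\mathfrak m_\varepsilon+\varepsilon^2\operatorname{Vol}$ over the $\varepsilon$-admissible regions with $R\le R_1$. By Lemma 3 a maximizer $G_\varepsilon$ exists, and its volume is bounded independently of $\varepsilon$.

The hull of $G_\varepsilon$ has the same area and, by (3), no smaller $\mathfrak m_\varepsilon$. The volume term therefore forces $G_\varepsilon^*=G_\varepsilon$. Comparison with $E_0$ shows that its $Q$-term is at least $\varepsilon R_0^n-C\varepsilon^2>0$.

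Suppose that $R=R(G_\varepsilon)<R_1$. By (4), Lemma 4 applies with $\lambda=\lambda_\varepsilon(R)$ and $\theta=\varepsilon^2$. On an essential component it gives a smooth $a>0$ with
$$Pa\ge\tfrac{nd}2\varepsilon a .$$
So $P$ has positive first eigenvalue, contradicting Lemma 1.

Hence $R(G_\varepsilon)=R_1$. Also $\mathfrak m_\varepsilon(G_\varepsilon)\ge\mathfrak m(E)-C\varepsilon^2$. Let $\varepsilon\to0$, using Lemma 3 and upper semicontinuity. ∎

## 5. The limit at infinity

**Proposition 6.** *Let $m'>m$, with $m'>0$ if $\kappa=0$. Every admissible $E$ with $R(E)$ sufficiently large satisfies $\mathfrak m(E)\le m'$.*

*Proof.* Write $\Sigma=\partial E$, $U=M\setminus E$, $R=R(E)$ and $\lambda=\lambda(R)$. Thus $0\le\eta\le\lambda\le1$. Constants and error terms below are uniform in $E$, and $o(1)$ refers to $r\to\infty$.

On the end, put
$$V=\sqrt{r^2-\kappa},\qquad\partial_s=V\partial_r,\qquad X=r\partial_s,\qquad\sigma=\langle\partial_s,\nu\rangle/|\partial_s| .$$
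Let $\omega$ be the pullback of the volume form of $N$. We identify $d$-forms on $\Sigma$ with functions by means of the area element. For a vector field $Y$, set
$$\mathcal D(Y)=\operatorname{div}_\Sigma Y-H\langle Y,\nu\rangle .$$
Then $\int_\Sigma\mathcal D(Y)=0$ for Lipschitz $Y$.

The Lie derivative of $b$ along $X$ is $2Vb$. Hence that of $g$ is $2Vg-nVr^{2-n}h+o(r^{-d})$. Also $h(\partial_s,\cdot)=0$ and $g(\partial_s,\cdot)=\mathrm ds+o(r^{-n})$. These facts give
$$\mathcal D(X)=d\,(V-r\eta\sigma-\mu r^{-d})+r^{-d}\big(O(1-\sigma)+o(1)\big),\tag{9}$$
$$\mathcal D(\partial_s)=e+O(r^{-2}),\qquad e:=d-1+\sigma^2-d\eta\sigma,\tag{10}$$
$$\mathrm ds(X^\top)=r\big(1-\sigma^2+o(r^{-n})\big),\qquad\omega|_\Sigma=r^{-d}\big(\sigma+O(r^{-n})\big).\tag{11}$$

For large $r_1$, let $\chi(r)$ be a cutoff equal to $0$ for $r\le r_1/2$ and to $1$ for $r\ge r_1$. Comparison with $E\cup M_{r_1}$ bounds $|\Sigma\cap M_{r_1}|$ independently of $E$.

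*Step 1: if $\kappa=0$, then $E$ contains any given $M_t$ once $R$ is large.*

We have $1-\eta\sigma\ge\frac12(1-\sigma)$. Integrating $\mathcal D(\chi X)$ gives
$$\int_{\Sigma\setminus M_{r_1}}r(1-\sigma)\le C(r_1)+C\int_{\Sigma\setminus M_{r_1}}r^{-d}.$$
By Stokes' theorem, $\int_\Sigma\chi\omega$ is bounded. By (11), $r^{-d}\le2\omega|_\Sigma+2r^{-d}(1-\sigma)$. For large $r_1$ the last term can be absorbed, and we obtain
$$\int_{\Sigma\setminus M_{r_1}}r(1-\sigma)\le C.\tag{12}$$

By Lemma 3(a), $\sigma$ is uniformly Hölder continuous on $\Sigma$. So (12) forces $\sigma\ge\frac12$ on $\{r\ge r_2\}$, for a fixed $r_2$. Consequently
$$E\setminus M_{r_2}=\{(r,x):r_2<r\le\rho(x)\}$$
for a continuous $\rho:N\to[r_2,\infty)$. Where $\rho>r_2$, we have $|D\rho|_\gamma\le C\rho^2(\sqrt{1-\sigma}+\rho^{-n})$. Thus $1/\rho$ is uniformly Lipschitz, and (12) gives
$$\int_N\rho^{n-4}|D\rho|^2\le C.$$

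Suppose $\min\rho\le t$ and $\max\rho\ge2t$. Let $v$ be the truncation of $t/\rho$ to $[\frac12,1]$. It is $Ct$-Lipschitz with oscillation $\frac12$, so it differs from its mean $\bar v$ by at least $\frac18$ on a ball of radius $c/t$. The Sobolev–Poincaré inequality with the subcritical exponent $q=4d/(2d-3)$ yields
$$c\,t^{3/2-d}\le\|v-\bar v\|_q^2\le C\int_N|Dv|^2\le Ct^{1-d}.$$
This bounds $t$. Since $E$ is outer-minimizing, $\max\rho\to\infty$ as $R\to\infty$. Hence $\min\rho\to\infty$ too. As $U$ is connected, the claim follows.

*Step 2: a pointwise calibration.*

Let $\kappa\in\{0,1\}$, and put
$$B=2m'+\tfrac{2\kappa}nR^{n-2},\qquad F(\eta)=(\lambda^2-\eta^2)^{d/n}.$$
We must show that $\int_\Sigma F(\eta)\le B^{d/n}|N|$.

We choose a small $w_0>0$, then a large $r_1$, and finally take $R$ large. Define
$$w=\min\{B^{1/n}/r,\ w_0\},\qquad\zeta=\sqrt{\lambda^2-w^n},\qquad\phi=\zeta/w,$$
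$$Y=\phi\,\partial_s,\qquad\Omega=\Big[(rw)^d+\tfrac{2d}nB^{-1/n}(\mu-m)\Big]\omega .$$
These choices make $\zeta$ as close to $1$, and $\phi$ as large, as we wish. Let $r_*=B^{1/n}/w_0$. If $\kappa=0$, then $r_*$ is independent of $R$ and we take $r_1>r_*$. If $\kappa=1$, then $B$ and $r_*$ tend to infinity with $R$. We claim that
$$F(\eta)\le\tfrac2n\mathcal D(Y)+\Omega|_\Sigma\quad\text{a.e. on }\Sigma\setminus M_{r_1}.\tag{13}$$
Almost everywhere on $\Sigma\cap\{r=r_*\}$ the tangential gradient of $r$ vanishes, so either computation below applies there.

*The range $r\ge r_*$.* The tangent line of the concave function $F$ at $\zeta$ gives $F(\eta)\le w^d+\frac{2d}n\phi(\zeta-\eta)$. We deduce that
$$F(\eta)\le w^d+\tfrac{2d}n\phi\Big[\zeta-\eta\sigma-\tfrac1{16}(1-\sigma)\Big].\tag{14}$$
For $\eta\ge\frac12$ this follows from the tangent-line bound. For $\eta\le\frac12$ the bracket is at least $\frac18$, while $F\le1$ and $\phi$ is large.

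The weighted AM–GM inequality gives
$$r^2\zeta^2=r^2-2m'r^{2-n}-\kappa\Big[\frac{n-2}n\Big(\frac rR\Big)^2+\frac2n\Big(\frac Rr\Big)^{n-2}\Big]\le V^2-2m'r^{2-n}.$$
Hence $V\ge r\zeta+(m'-o(1))r^{-d}$. In this range $Y=B^{-1/n}\zeta X$ and $0\le\partial_s\zeta\le C$. By (9) and (11),
$$\tfrac2n\mathcal D(Y)\ge\tfrac{2d}n\phi(\zeta-\eta\sigma)+\tfrac{2d}nB^{-1/n}r^{-d}\big[\zeta(m'-\mu)-C(1-\sigma)-o(1)\big].$$
Since $Br^{-n}=w^n$, (11) also gives
$$\Omega|_\Sigma\ge w^d\sigma+\tfrac{2d}nB^{-1/n}r^{-d}\big[(\mu-m)\sigma-Cw^n-o(1)\big].$$
Add these two inequalities and subtract (14). The right side of (13) minus its left side is at least
$$\Big(\tfrac d{8n}\phi-w^d-CB^{-1/n}r^{-d}\Big)(1-\sigma)+\tfrac{2d}nB^{-1/n}r^{-d}\big[m'-m-C(1-\zeta)-Cw^n-o(1)\big].$$
Here $C$ does not depend on $w_0$ or $r_1$, and $B^{-1/n}r^{-d}=r^{-n}\phi/\zeta$. Both terms are nonnegative by our choices.

*The range $r_1\le r\le r_*$.* Here $\kappa=1$, $w=w_0$, and $\phi$ is constant. We have
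$$e=\tfrac d2\big[(1-\eta^2)+(\eta-\sigma)^2\big]+\big(\tfrac d2-1\big)(1-\sigma^2).$$
By Young's inequality,
$$F(\eta)\le(2e/d)^{d/n}\le\tfrac2n\phi e+\tfrac1n\phi^{-d}\le\tfrac2n\phi e+\tfrac12w_0^d .$$
For $\sigma\ge\frac34$ this implies
$$F(\eta)\le\tfrac2n\phi e+w_0^d\big(\sigma-\tfrac14\big).$$
The same inequality holds for $\sigma\le\frac34$, because then $e\ge\frac1{16}$ and $\phi$ is large. By (10) and (11), the right side of (13) is at least $\frac2n\phi e+w_0^d\sigma-C(w_0)r^{-2}$. So (13) holds for large $r_1$.

*Step 3: integration.*

The form $\Omega$ is closed for $r\ge r_*$, and its integral over a large slice is $B^{d/n}|N|$. If $\Sigma$ misses $M_{r_1}$, then $E\supset M_{r_1}$. In that case (13) and Stokes' theorem give
$$\int_\Sigma F(\eta)\le B^{d/n}|N|-\int_U\mathrm d\Omega\le B^{d/n}|N|,$$
because $rw$ is nondecreasing. By Step 1, this finishes the case $\kappa=0$.

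Suppose that $\kappa=1$ and $\Sigma$ meets $M_{r_1}$. Use $\chi Y$ and $\chi\Omega$ instead. They and their first derivatives are bounded on $M_{r_1}$ independently of $R$. On $\{r_1<r<r_*\}$, the form $\mathrm d\Omega$ is at least a fixed positive multiple of the volume form. Thus
$$\int_\Sigma F(\eta)\le B^{d/n}|N|+C-c\operatorname{Vol}\big(U\cap\{r_1<r<r_*\}\big).\tag{15}$$

For $x\in U$ in the end, let $v(t)=\operatorname{Vol}(U\cap B_t(x))$. Comparison with $E\cup B_t(x)$ and the isoperimetric inequality give $v^{d/n}\le Cv'$. Hence $v(1)\ge c$. The connected set $U$ meets every slice $\{r=t\}$ with $t>r_1$. So the volume in (15) tends to infinity with $r_*$, and the required bound holds for large $R$. ∎

**Proof of (1).** Propositions 5 and 6 give $\mathfrak m(E)\le m'$ for every admissible $E$ and every permitted $m'$. If $\kappa=0$, then $\mathfrak m(E_0)>0$ forces $m>0$. In both cases we may let $m'\downarrow m$, and so
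$$\mathfrak m(E)\le m\quad\text{for every admissible }E.\tag{16}$$
Taking $E=E_0$ gives (1). ∎

## 6. Rigidity

Assume that $\mathfrak m(E_0)=m$ and that $E_0$ is strictly outer-minimizing. Call an admissible $E$ *extremal* if $\mathfrak m(E)=m$. Call $(E,\Gamma)$ a *good pair* if $E$ is extremal and $\Gamma$ is an essential component of $\partial E$ on which $\eta$ is a constant in $(0,\lambda)$. Here and below $\lambda=\lambda(R(E))$.

*Step 1: equality in Lemma 1.*

Let $E$ be extremal and strictly outer-minimizing, with $Q_\lambda(E)>0$. By (4) and (16), Lemma 4 applies with $\theta=0$. On an essential nonminimal component $\Gamma$ it gives $Pa\ge0$ with $a>0$. So equality holds in Lemma 1, $P=-\Delta$, and $a$ is constant. Hence either $\eta\equiv\lambda$ on $\Gamma$, or $(E,\Gamma)$ is good. If $\kappa=1$, then also $\partial E=\Gamma$, and $Q_\lambda(E)>0$ excludes the first alternative.

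By (3) and (16), the hull of an extremal region is extremal. Equality in (6) shows that its boundary contains almost all of the set $\{\eta>0\}$. So if $(E,\Gamma)$ is good, then so is $(E^*,\Gamma)$. Thus the equality conclusions of Lemma 1 hold for every good pair.

*Step 2: there are good pairs arbitrarily close to $E_0$.*

Fix an essential component $S$ of $\partial M$, and take $R_1>R_0$ close to $R_0$. By Lemma 3 and strictness, every member of $\mathcal C$ with $R\le R_1$ is bounded by a small graph over $\partial M$.

Consider those members whose boundary contains $\partial M\setminus S$. This subclass is closed. It also contains every hull, with $R\le R_1$, obtained after moving only the component near $S$. This is because a nonzero outward graph over another component of $\partial M$ has strictly larger area than that component.

The proof of Proposition 5 needs to move only one essential component, so it applies within this subclass. After taking a hull, we obtain a strictly outer-minimizing extremal $E$ with $R(E)=R_1$ and
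$$\partial E=\Gamma\cup(\partial M\setminus S).$$
It has $Q_\lambda(E)=2m+\frac{2\kappa}nR_1^{n-2}>0$.

The component $\Gamma$ is not minimal, since otherwise $\mathfrak m(E)=\frac12(R_1^n-\kappa R_1^{n-2})>m$. If $\kappa=0$, then $\eta\not\equiv\lambda=1$ for $R_1$ near $R_0$, since $H$ tends weakly to zero as $R_1\downarrow R_0$. By Step 1, $(E,\Gamma)$ is good.

*Step 3: good pairs propagate outward.*

Let $(E,\Gamma)$ be good, with $E=E^*$. We first check that any $C^2$-small perturbation $\Gamma'$ of $\Gamma$ gives an admissible region $E'$.

By Lemma 3 and strictness, the hull of $E'$ is $C^1$-close to $E$. Its boundary component near $\Gamma$ has area at least $|\Gamma'|$, because the outward translates of $\Gamma'$ form a mean-convex foliation of a collar of fixed width. Its other boundary components have total area at least $|\partial E\setminus\Gamma|$, because $E$ is outer-minimizing. So $E'$ is outer-minimizing. The condition $\eta\le\lambda$ persists: if $\kappa=0$ then $\lambda$ is constant, and if $\kappa=1$ there are no other components.

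Put $\beta=\frac{nd}2(\lambda^2-\eta^2)>0$. On $\Gamma$ we have $L=-\Delta+\beta$. The implicit function theorem gives a foliation by hypersurfaces $\Gamma_t$ of constant mean curvature $H_\Gamma+t$, with normal speed $L^{-1}1>0$. Let $E_t$ be the corresponding regions, and set
$$D(t)=m-\mathfrak m(E_t)\ge0.$$

The first variation of $\mathfrak m$ at $\Gamma_t$ is
$$\delta\mathfrak m(\psi)=k_t\int_{\Gamma_t}(\beta-L)\psi,$$
with $k_t$ positive and continuous in $t$. When $\kappa=1$, the terms from the explicit dependence on $R$ cancel, since $\partial Q_\lambda/\partial(\lambda^2)=R^n$ for constant $\eta$.

By Lemma 1 and continuity, the first two eigenvalues of $L$ satisfy $0<\Lambda_1\le\beta\le\Lambda_2-c$ for small $t$. Write $1=\psi_1+q$, with $\psi_1$ in the first eigenspace and $q$ orthogonal to it. Put $\psi=L^{-1}q$. Expanding in eigenfunctions gives
$$\delta\mathfrak m(\psi_1)\ge0,\qquad-C\|q\|_2^2\le\delta\mathfrak m(\psi)\le-c\|q\|_2^2 .$$
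The speed of the foliation is $\psi_1/\Lambda_1+\psi$, so $D'\le C\|q\|_2^2$.

As $t\to0$, we have $\psi\to0$ smoothly, and $\|\psi\|_{W^{2,2}}\le C\|q\|_2$. Near $\Gamma$, the functional $\mathfrak m$ is built smoothly from integrals of smooth functions of the 2-jet of the graph. Apply (16) and Taylor's theorem to the normal graph of $-s\psi$ over $\Gamma_t$. This gives
$$D(t)\ge(cs-Cs^2)\|q\|_2^2 .$$
Fixing a small $s>0$, we get $D'\le CD$. Since $D(0)=0$, we have $D(t)=0$ for small $t\ge0$. So these pairs $(E_t,\Gamma_t)$ are good.

*Step 4: identification of the metric.*

By Step 1, the leaves are umbilic and their speed $L^{-1}1$ is constant on each leaf. The swept metric is therefore
$$\mathrm d\tau^2+\varrho(\tau)^2\gamma',\qquad|\Gamma|_{\gamma'}=|N|,\qquad\mathrm{Sc}_{\gamma'}=-d(d-1)\kappa,$$
and it has scalar curvature $-nd$. Integrating this scalar curvature equation gives
$$\eta^2=1-\kappa\varrho^{-2}-2m_1\varrho^{-n}$$
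for a constant $m_1$. Along the foliation $\eta$ increases, and $\varrho^n(\lambda^2-\eta^2)=2m_1+\frac{2\kappa}n\varrho^{n-2}$ does not decrease. So $0<\eta<\lambda$ persists.

By Lemma 3, upper semicontinuity and (16), a limit of these good pairs at finite $\tau$ is good. Taking its hull, we can restart Step 3. The foliation therefore continues for all $\tau\ge0$, through nested regions.

The leaves with $\tau>0$ fill an open and closed subset of the connected set $M\setminus E$, so they fill all of it. Hence $\partial E=\Gamma$, $\partial M=S$, and $m_1=\mathfrak m(E)=m$.

Now let $R_1\downarrow R_0$ in Step 2. The constant mean curvature hypersurfaces $\Gamma$ converge smoothly to $S$. Their normal exponential maps converge, and the limiting normal rays minimize distance to $S$. So $M=[0,\infty)\times S$, with a metric of the same warped form, where $\varrho(0)=R_0$ and $\varrho'(0)=0$.

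If $\lambda(R_0)=0$, the scalar curvature equation would make $\varrho$ constant, contradicting the asymptotics. Thus $\varrho$ is the Kottler warping function of mass $m$. Both $r$ and $\varrho$ are comparable to $e^\tau$. The sectional curvatures tangent to the leaves are
$$-1+(\sec_{\gamma'}+\kappa)\varrho^{-2}+2m\varrho^{-n}.$$
They must equal $-1+O(r^{-n})$, so $\sec_{\gamma'}=-\kappa$. This completes the proof of Theorem A. ∎

**Proof of Corollary B.** Lemma 2 does not use that $\partial M$ is minimal or outer-minimizing. It shows that $\partial E_0^*$ is smooth, minimal and strictly outer-minimizing. Its exterior is connected and satisfies (T). Theorem A gives
$$m\ge\min_{R>0}\tfrac12(R^n-R^{n-2})=-\frac1n\Big(\frac{n-2}n\Big)^{(n-2)/2}.$$
Equality would be an equality case of Theorem A with $\lambda(R_0)=0$, which was excluded in Step 4. Kottler exteriors with $R_0^2\downarrow(n-2)/n$ show that the constant is sharp. ∎
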